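\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ecal}{\mathcal E}

\begin{document}
\title[Limit theorems for a driven tracer]{Limit theorems for a driven tracer in the symmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One particle of a finite-range symmetric exclusion process on $\Z^d$ is pulled by a constant force. We prove that it has a deterministic, non-zero velocity and satisfies a functional central limit theorem. This holds for every force, every density and every dimension, apart from the one-dimensional nearest-neighbor case, where the displacement is known to be of order $\sqrt t$. For such tracers it confirms a conjecture of Landim, Olla and Volchan.
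\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge1$ and $\rho\in(0,1)$, and write $\Z^d_*:=\Z^d\setminus\{0\}$. Let $p$ and $q$ be non-negative, finitely supported functions on $\Z^d_*$. We assume that $p$ is symmetric and that its support generates $\Z^d$. At time $0$ a distinguished particle, the \emph{tracer}, is at the origin, and every other site holds an ordinary particle with probability $\rho$, independently. An ordinary particle tries to jump by $z$ at rate $p(z)$, and the tracer tries at rate $q(z)$. A jump takes place only if the target is empty. An empty site is called a \emph{hole}, and $X_t$ denotes the position of the tracer.

For example, let $d=2$, let $p=1$ on the four unit vectors, and let $q$ agree with $p$ except that $q(e_1)=2$. The initial mean velocity of the tracer is $(1-\rho)e_1$. As it advances, it pushes particles ahead of itself and leaves holes behind. Thus the product measure is not invariant for the configuration seen from the tracer, and no explicit invariant measure is available to replace it.

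When $q=p$ this difficulty is absent. Kipnis and Varadhan \cite{KV} proved the central limit theorem in that case, and Arratia \cite{A} found the exceptional scaling $t^{1/4}$ for nearest-neighbor jumps on $\Z$. Landim, Olla and Volchan \cite{LOV} studied the driven tracer with nearest-neighbor jumps on $\Z$, where particles cannot pass each other, and showed that its displacement is of order $\sqrt t$. The conjecture that the displacement is linear in all other cases goes back to their work; see the account in \cite{W2}. For $d\ge3$, Loulakis \cite{L} proved the Einstein relation, which concerns the limit of vanishing force and gives linear displacement when the force is weak. Wang obtained limit theorems on $\Z$ when the particles that fall behind the tracer are removed \cite{W1}, and linear lower bounds when the ordinary particles have a drift \cite{W2}. To our knowledge, the existence of a non-zero velocity at an arbitrary force, and the central limit theorem, were open in every dimension.

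A related model is a random walk that is steered by the exclusion process but does not act on it. Limit theorems for such walks are proved in \cite{ASV,HS,HKT}. There the environment stays in equilibrium, which is not the case here.

We say that the tracer is \emph{driven} if $q$ is not symmetric and one of the following holds:
\begin{itemize}
\item[(a)] $q(z)=q_0(z)e^{\lambda\cdot z}$ for a symmetric function $q_0$ and a force $\lambda\in\R^d$;
\item[(b)] $q$ is supported on the unit vectors. Some of its values may be zero.
\end{itemize}
Our result is the following.

\begin{theorem}\label{main}
Let the tracer be driven. If $d=1$, assume that the support of $p$ is not $\{-1,1\}$. Then there are a vector $v\neq0$ and a matrix $\Sigma$ such that
\begin{align}
&\lim_{t\to\infty}\frac{X_t}{t}=v\qquad\text{a.s.},\label{lln}\\
&\Big(\frac{X_{nt}-ntv}{\sqrt n}\Big)_{t\ge0}\Longrightarrow\text{Brownian motion with covariance }\Sigma,\label{clt}
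\end{align}
as $n\to\infty$, in the Skorokhod space. The matrix $\Sigma$ is positive definite on the span of the support of $q$. In case {\rm(a)}, $\lambda\cdot v>0$.
\end{theorem}

We do not treat long-range rates $q$ which are not of the form (a). Our constants are not uniform as $\lambda\to0$, so we make no claim about the Einstein relation.

The proof follows the cut point method in the form Collevecchio \cite{C} gave it for vertex-reinforced jump processes on trees. The process is built from Poisson clocks, so that a fresh copy can be started on the same clocks. One bounds the tail of the first time at which the process detaches from its past, and then splits the path at such times. In \cite{C} the past is a set of vertices, and the geometry of the tree keeps the walk away from it. Here the past is the set of particles and holes that the tracer has examined, and it moves. The main new step is to show that the tracer outruns it, in spite of the jam that the tracer itself creates (Lemma~\ref{holes} and Proposition~\ref{behind}).

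Some other ingredients are also borrowed. Revealing the exclusion process only where the walker looks is used in \cite{ASV,HS}. Comparing a self-interacting walk with copies restarted on the same noise is used in \cite{ES}. Spectral estimates were used to prove ballisticity of reversible walks in \cite{Sh}.

\section{Preliminary definitions and properties}

Constants $c,C$ depend only on $d,p,q,\rho$. A function of an integer $t$ is \emph{negligible} if it is $O(t^{-K})$ for every $K$. A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if the probability of the complement is negligible. Let $\ell$ be the largest Euclidean norm of a point in the support of $p$ or $q$.

A \emph{bond} is a pair $\{x,y\}\subset\Z^d_*$ with $p(y-x)>0$. By assumption, for each $z$ in the support of $p$ there is $z'\neq\pm z$ in that support. For any such pair, the path $z,\,z+z',\,z'$ avoids the origin. Hence every path through the origin can be rerouted with boundedly many extra steps, and
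\begin{equation}\label{conn}
\text{any $x,y\in\Z^d_*$ are joined by a path of at most $C(|x|+|y|)$ bonds.}
\end{equation}
In particular, the transposition of $x$ and $y$ is a product of at most $C(|x|+|y|)$ transpositions of bonds of this path.

We construct the process in the frame of the tracer. Attach to each bond $\{x,y\}$ a Poisson process on $\R$ of rate $p(y-x)$. Attach to each $z$ a Poisson process of rate $q(z)$, whose points are called \emph{attempts}. Each attempt carries a coin, equal to $1$ with probability $\rho$ and to $0$ otherwise. All these objects are independent, and $\Fcal_t$ is the $\sigma$-algebra that they generate up to time $t$.

For $u\in\Z$, the \emph{process started at $u$} is defined as follows. At time $u$ each site of $\Z^d_*$ holds one unmarked \emph{agent}, and $X^u_u=0$.
\begin{itemize}
\item When a bond rings, the agents at its ends are exchanged.
\item At an attempt of type $z$, the agent at $z$ is \emph{tested}. If it is unmarked, it becomes marked and takes the value of the coin as its permanent color. If its color is $1$, nothing moves. If its color is $0$, then $X^u$ increases by $z$, the tested agent goes to $-z$, and every other agent goes from its site $x$ to $x-z$.
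\end{itemize}
Let $\Mcal^u(s)$ be the finite set of sites of the marked agents at time $s$. The \emph{location} of an agent is its site plus $X^u_s$, that is, its position in the fixed frame. An agent is \emph{in contact} if its site $x$ satisfies $|x|\le\ell$.

In the \emph{colored version}, all agents receive independent Bernoulli$(\rho)$ colors at the start, and the coins are ignored. This is the process of Theorem~\ref{main}, with color $1$ for particles and color $0$ for holes. A color has no influence before the agent is first tested. Therefore the joint law of the tracer, the agents and the marks is the same in the two versions. We write $X=X^0$.

\begin{definition}
For $s\in\Z$ and $B\subset\Z^d_*$, let $D_s(B)$ be the event that, in the process started at $s$, no agent which starts in $B$ is tested during $[s,s+1]$ or is in contact during $[s+1,\infty)$. Define $D^t_s(B)$ in the same way, with $[s+1,s+t]$ in place of $[s+1,\infty)$.

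An integer $s>u$ is a {\bf cut time} for $u$ if $D_s(\Mcal^u(s))$ holds. The first one is denoted by $\tau(u)$. We call $s$ a {\bf common cut time} if it is a cut time for every $u<s$.
\end{definition}

For fixed $B$, the event $D_s(B)$ is independent of $\Fcal_s$, and $D_s^t(B)$ is determined by the clocks and coins in $(s,s+t]$.

\begin{proposition}[Restriction principle]\label{restr}
Let $s$ be a cut time for $u$. After time $s$ the processes started at $u$ and at $s$ move their agents in the same way, and $X^u_t-X^u_s=X^s_t$ for all $t\ge s$. The marked agents of the first process are those of the second, together with those that were marked at time $s$.
\end{proposition}

\begin{proof}
Use induction over the attempts after $s$. As long as the two processes agree, they test the same agent. By the definition of a cut time, this agent was unmarked at time $s$. So it has, or now receives, the same color in both.
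\end{proof}

\section{The tracer is superdiffusive}

In this section we use the colored version started at $0$, and denote its filtration by $(\Gcal_t)$. Let $\eta_t(x)$ be the color at the site $x\in\Z^d_*$. The presence of holes near the tracer is measured by
\[
W(\eta):=\sum_{x\in\Z^d_*}\frac{1-\eta(x)}{|x|^{d+2}},\qquad W_t:=W(\eta_t),\qquad A_t:=\int_0^tW_u\,du .
\]
Notice that $W$ is bounded. We first show that the tracer advances whenever holes are near.

\begin{proposition}\label{FK}
There are $\theta\in\R^d$ and $\kappa>0$ such that
\begin{equation}\label{fk}
\E\big[\exp(\kappa A_t-\theta\cdot X_t)\big]\le1\qquad\text{for all }t\ge0 .
\end{equation}
Moreover, $\theta\cdot z_0>0$ for some $z_0$ with $q(z_0)>0$. In case {\rm(a)} we can take $\theta=\lambda$.
\end{proposition}

\begin{proof}
Let $\nu$ be the Bernoulli$(\rho)$ product measure on $\{0,1\}^{\Z^d_*}$. Put $(\sigma_z\eta)(x)=\eta(x+z)$ for $x\ne-z$, and $(\sigma_z\eta)(-z)=\eta(z)$. This map preserves $\nu$. The semigroup $f\mapsto\E_\eta[e^{\kappa A_t-\theta\cdot X_t}f(\eta_t)]$ on $L^2(\nu)$ has generator
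\[
\mathcal Lf=\mathcal L_0f+\sum_zq(z)(1-\eta(z))\big(e^{-\theta\cdot z}f\circ\sigma_z-f\big)+\kappa Wf .
\]
Here $\mathcal L_0$ is the self-adjoint generator of the exchanges along bonds, and the other terms are bounded operators. It suffices to prove $\langle f,\mathcal Lf\rangle\le0$, because the semigroup is then a contraction.

Let $\Ecal(f)=\frac12\sum_{\{x,y\}}p(y-x)\|f^{xy}-f\|^2$ be the Dirichlet form of $\mathcal L_0$, where $f^{xy}$ is $f$ composed with the exchange of $x$ and $y$. Set $h_x:=\|(1-\eta(x))f\|$. Since $h_y=\|(1-\eta(x))f^{xy}\|$, we have $|h_x-h_y|\le\|f^{xy}-f\|$. By \eqref{conn} and Cauchy--Schwarz,
\begin{equation}\label{hxy}
(h_x-h_y)^2\le C(|x|+|y|)\,\Ecal(f).
\end{equation}
Let $F$ consist of the points $\pm z$ with $q(z)>0$, and put $\Pi(h):=\sum_{z,z'\in F}(h_z-h_{z'})^2$. By \eqref{hxy}, for some $c_0>0$,
\begin{equation}\label{two}
\tfrac12\Ecal(f)\ge c_0\Pi(h),\qquad
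\langle f,Wf\rangle=\sum_x\frac{h_x^2}{|x|^{d+2}}\le C\Big(\Ecal(f)+\sum_{z\in F}h_z^2\Big).
\end{equation}
Cauchy--Schwarz also gives $\langle f,(1-\eta(z))f\circ\sigma_z\rangle\le h_zh_{-z}$. Hence
\[
\langle f,\mathcal Lf\rangle\le-\Ecal(f)-Q_\theta(h)+\kappa\langle f,Wf\rangle,\qquad
Q_\theta(h):=\sum_zq(z)\big(h_z^2-e^{-\theta\cdot z}h_zh_{-z}\big).
\]
In view of \eqref{two}, a small $\kappa$ will do if $Q_\theta+c_0\Pi$ is positive definite on $\R^F$.

Consider $Q(h):=\frac12\sum_{z\in F}\big(\sqrt{q(z)}\,h_z-\sqrt{q(-z)}\,h_{-z}\big)^2$. The form $Q+c_0\Pi$ is positive definite: $\Pi$ vanishes only on constants, and $Q(1)>0$ because $q$ is not symmetric. In case (a), $Q_\lambda=Q$. In case (b), choose $e^{2\theta_i}=q(e_i)/q(-e_i)$ if both rates are positive, and $\theta_i=0$ if both vanish. If only $q(\pm e_i)$ is positive, let $\theta_i\to\pm\infty$. Then $Q_\theta\to Q$, so a finite $\theta$ works.

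Finally, $Q_\theta(1)=\sum_zq(z)(1-e^{-\theta\cdot z})>0$, which yields $z_0$.
\end{proof}

To use \eqref{fk} we need a lower bound on $A_t$. We begin by collecting the fluctuations that have to be excluded.

For an agent $\alpha$, let $N^\alpha_t$ be the sum of those changes of its location, up to time $t$, which it makes from a site that is not in contact. From such a site it jumps by $z$ at rate $p(z)$, and jumps of the tracer do not change its location. Thus $N^\alpha$ is a martingale with bounded jumps and bounded jump rate.

Let $g_r(x)$ be the transition probability of the random walk with rates $p$. For $r\ge1$ and $z$ in the support of $p$ we have (see the Appendix)
\begin{equation}\label{heat}
\begin{aligned}
&g_r(x)\le Cr^{-1/2},&&|g_r(x+z)-g_r(x)|\le\frac{C}{r+|x|^2},\\
&|\partial_rg_r(x)|\le Cr^{-3/2},&&\sum_x|g_r(x+z)-g_r(x)|^2\le Cr^{-3/2}.
\end{aligned}
\end{equation}
Let $\xi_t(y)$ be the indicator that an ordinary particle has location $y$. For $x\in\Z^d$ and $0\le t\le b-1$, define the smoothed density
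\[
S^{x,b}_t:=\sum_yg_{b-t}(y-x)\,\xi_t(y).
\]
Jumps of the tracer do not change $\xi$. Write $\varphi=g_{b-t}(\cdot-x)$. If jumps onto the tracer were allowed, the drift of $S^{x,b}$ would vanish, by the symmetry of $p$ and the heat equation. The suppressed jumps leave the drift
\[
\gamma_t=\sum_zp(z)\,\eta_t(z)\big(\varphi(X_t+z)-\varphi(X_t)\big).
\]
Write $\eta_t(z)=1-(1-\eta_t(z))$. The first part gives $\partial_rg_r(X_t-x)$ at $r=b-t$, and the second part is present only when a hole is in contact. By \eqref{heat},
\begin{equation}\label{drift}
|\gamma_t|\le\frac{C}{(b-t)^{3/2}}+\frac{CW_t}{b-t+|X_t-x|^2}.
\end{equation}
The process $U^{x,b}_t:=S^{x,b}_t-\int_0^t\gamma_u\,du$ is a martingale. Its jumps are at most $C/(b-t)$, and its predictable variation grows at rate at most $C(b-t)^{-3/2}$.

\begin{definition}
Let $C_0:=2\sum_zq(z)$. A {\bf block} is a pair of integers $n\ge0$, $m\ge1$. It is {\bf bad} if one of the following occurs.
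\begin{itemize}
\item[(B1)] There are more than $C_0m$ attempts in $[n,n+m]$.
\item[(B2)] Some agent $\alpha$ which is in contact at some time of $[n,n+m]$ satisfies $\sup_{n\le t\le n+m}|N^\alpha_t-N^\alpha_n|>m^{3/5}$, or changes location more than $m^{3/5}$ times in $[n,n+1]$.
\item[(B3)] For some integer $b\in[n+m,n+2m]$ and some $x$ with $|x-X_n|\le2C_0\ell m$, either $\sup_{n\le t\le b-m}|U^{x,b}_t-U^{x,b}_n|>m^{-1/8}$, or $n=0$ and $S^{x,b}_0>\rho+m^{-1/8}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{bad}
The event that $(n,m)$ is bad belongs to $\Gcal_{n+m}$. Its probability is at most $\varepsilon_m:=C\exp(-cm^{1/5})$. For $n\ge1$ the same bound holds conditionally on $\Gcal_n$.
\end{lemma}

\begin{proof}
Measurability is clear, and (B1) is a Poisson tail.

The site of an agent makes bounded jumps at a bounded rate. So an agent at distance $k\ge Cm$ at time $n$ comes into contact by time $n+m$ with probability at most $e^{-ck}$. For each of the $O(m^d)$ remaining agents, Theorem~\ref{freedman} and a Poisson tail bound the probability in (B2) by $C\exp(-cm^{1/5})$.

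In (B3) there are $O(m^{d+1})$ pairs $(x,b)$. On $[n,b-m]$ the martingale has jumps at most $C/m$ and predictable variation at most $Cm^{-1/2}$. Theorem~\ref{freedman} gives the bound $C\exp(-cm^{1/4})$. Hoeffding's inequality gives the same bound for $S_0^{x,b}$, since $\sum_yg_b(y)^2\le Cm^{-1/2}$.
\end{proof}

The next lemma says that the tracer can be jammed only if many holes were near it in the past. Define
\[
I(r):=\int_0^r\frac{W_u\,du}{1+r-u+|X_r-X_u|^2}.
\]

\begin{lemma}\label{holes}
There are $m_*$ and $c_1>0$ with the following property. Let $r\ge0$, let $m_0\ge m_*$ be an integer, and suppose that no block $(n,m)$ with $m\ge m_0$ and $r-2m\le n\le r$ is bad. Then
\[
I(r)\ge c_1\qquad\text{or}\qquad W_r\ge c_1m_0^{-(d+2)/2}.
\]
\end{lemma}

\begin{proof}
Take $x=X_r$ and $b=\lceil r\rceil+m_0$. Put $m_k=2^km_0$ and $n_k=\max(b-2m_k,0)$, where $k$ runs from $0$ to the first index with $n_k=0$. The intervals $[n_0,r]$ and $[n_k,b-m_k]$, $k\ge1$, partition $[0,r]$ up to endpoints. We have $b\in[n_k+m_k,n_k+2m_k]$. Since $(n_k,2m_k)$ is not bad, $|x-X_{n_k}|\le2C_0\ell m_k$. Since $(n_k,m_k)$ is not bad, (B3) yields
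\[
U^{x,b}_r\le\rho+2\sum_km_k^{-1/8}\le\rho+Cm_0^{-1/8}.
\]
Integrating \eqref{drift}, we obtain
\[
S^{x,b}_r\le\rho+Cm_0^{-1/8}+CI(r).
\]
If there is no hole within distance $K\sqrt{m_0}$ of the tracer at time $r$, then Chebyshev's inequality and \eqref{heat} give $S^{x,b}_r\ge1-CK^{-2}-Cm_0^{-1/2}$. For large constants $K$ and $m_*$ this forces $I(r)\ge c$. If there is such a hole, then $W_r\ge(K\sqrt{m_0})^{-d-2}$.
\end{proof}

\begin{proposition}\label{super}
W.o.p., no block $(n,m)$ with $n\le t$ and $m\ge(\log t)^{10}$ is bad, and
\begin{equation}\label{At}
\theta\cdot X_t-\frac\kappa2A_t\ge\frac{ct}{(\log t)^{5(d+2)}} .
\end{equation}
Moreover, the following event holds w.o.p.:
\[
E_t:=\{\theta\cdot X_u\ge u^{9/10}\text{ for all real }u\ge t\}\cap\{\text{no block $(0,m)$ with $m\ge t$ is bad}\}.
\]
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{bad}. When it holds, Lemma~\ref{holes} applies to every $r\le t$ with $m_0=\lceil(\log t)^{10}\rceil$. Since $\int_0^tI(r)\,dr\le A_t\log(1+t)$, we get
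\[
c_1t\le\int_0^t\big(I(r)+m_0^{(d+2)/2}W_r\big)\,dr\le C(\log t)^{5(d+2)}A_t .
\]
By \eqref{fk} and Markov's inequality, $\theta\cdot X_t\ge\kappa A_t-(\log t)^2$ w.o.p. This proves \eqref{At}. The block $(t,m_0)$ bounds the motion of the tracer in $[t,t+1]$ by $C(\log t)^{10}$. A union bound over the integers larger than or equal to $t$, together with Lemma~\ref{bad}, gives the last claim.
\end{proof}

\section{$\tau(0)$ has a negligible tail}

For $L\ge0$ define
\[
B_L:=\{x\in\Z^d_*\colon |x|\le L\ \text{ or }\ \theta\cdot x\le-|x|^{1/2}\}.
\]
Our strategy has two parts:
\begin{itemize}
\item we bound from below the probability that the tracer escapes from all the agents in $B_L$;
\item we find many times at which all marked agents lie in $B_L$, with $L$ growing very slowly.
\end{itemize}

\begin{lemma}\label{escape}
Consider the process started at $0$.
\begin{itemize}
\item[i)] The probability that some agent starting in $\{\theta\cdot x\le-K\}$ is ever in contact tends to $0$ as $K\to\infty$.
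\item[ii)] $\PP\big(D_0^t(B_L)\setminus D_0(B_L)\big)$ is negligible, uniformly in $L\le\sqrt t$.
\end{itemize}
\end{lemma}

\begin{proof}
Work on $E_t$, with $t$ large.

i) Suppose that the agent starting at $x$ is first in contact at time $u$, and let $m=\max(\lceil u\rceil,t)$. Up to time $u$ its displacement is given by its martingale. So (B2) gives $|x-X_u|\le\ell+m^{3/5}$. If $u\ge t$, this implies $\theta\cdot x>0$. If $u<t$, then (B1) implies $|x|\le Ct$. Both are impossible when $\theta\cdot x\le-K$ and $K$ is a large multiple of $t$.

ii) Suppose that the agent starting at $x$ is out of contact during $[1,t]$ and next comes into contact at time $u>t$. Both parts of (B2), for the block $(0,\lceil u\rceil)$, give $|x-X_u|\le Cu^{3/5}$. Hence $\theta\cdot x\ge u^{9/10}-Cu^{3/5}>|\theta|\sqrt t$, and $x\notin B_L$.
\end{proof}

\begin{lemma}\label{clean}
For $L\ge2$ we have $\PP(D_0(B_L))\ge\exp(-CL^{d+1})$.
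\end{lemma}

\begin{proof}
By monotonicity we may assume that $L$ is large. Write $z=z_0$. By Lemma~\ref{escape} i), fix an integer $j\ge1$ such that, with probability at least $1/2$, no agent starting in
\[
H:=\{x\colon\theta\cdot x\le-j\,\theta\cdot z\}
\]
is ever in contact. Let $k=\lfloor L\rfloor+1$, so that $kz\notin B_L$. Let $R\le CL$ be an integer such that
\[
(R-j)\,\theta\cdot z>\max(|\theta|L,\,k\,\theta\cdot z)=:\beta .
\]
Consider the following program.
\begin{enumerate}
\item Transpose the sites $z$ and $kz$.
\item Repeat $R$ times: make an attempt of type $z$, then transpose $-z$ and $z$. The first coin is $0$.
\item Transpose $z$ and $-jz$.
\end{enumerate}
By \eqref{conn}, it can be carried out with at most $CL$ rings of bonds within distance $CL$ of the origin.

Let $\Lambda$ be the ball of radius $C_1L$, with $C_1$ large. Require that, during $(0,1]$, the attempts and the rings of bonds meeting $\Lambda$ are exactly those of the program, in order. The clocks involved have total rate $O(L^d)$, so this has probability at least $\exp(-CL^{d+1})$.

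Condition on this event and on the times of the program. Agents starting within distance $C_1L/2$ remain in $\Lambda$ and are moved only by the program. The other bonds move any agent at a bounded rate. So, with probability at least $1/2$, they move each agent starting at $|x|>C_1L/2$ by at most $|x|^{1/3}$ in total. Then these distant agents take no part in the program, and those from $B_L$ keep a location with negative $\theta$-component.

Only the agent from $kz$ is tested, and the tracer ends at $Rz$. Step (1) moves one other agent to the location $kz$. Step (2) changes the location of any other agent only by multiples of $-2z$. Thus, before step (3), the location of every agent from $B_L$ has $\theta$-component at most $\beta$. By the choice of $R$, none of them is involved in step (3), and at time $1$ their sites are all in $H$. The single marked agent is at $-jz\in H$.

Independently, with probability at least $1/2$, no agent starting in $H$ is ever in contact in the process started at $1$. In that case Proposition~\ref{restr} shows that $D_0(B_L)$ holds.
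\end{proof}

\begin{proposition}\label{behind}
Let $L=(\log t)^{1/(2d+2)}$. W.o.p., there are at least $t^{9/10}$ integers $s\in[1,t]$ with $\Mcal^0(s)\subset B_L$.
\end{proposition}

\begin{proof}
We use the colored version. Set
\[
K_0=100(d+2),\qquad a=\big\lceil(\log t)^{1/(4(d+1)K_0)}\big\rceil,\qquad\Phi_u=\theta\cdot X_u-\frac\kappa2A_u .
\]
Call an integer $s$ \emph{regular} if no block $(n,m)$ with $m\ge a$ and $n\le s\le n+m^{K_0}$ is bad. Call it a \emph{record} if $\sup_{[0,s]}\Phi>\sup_{[0,s-1]}\Phi$.

\smallskip
\emph{Step 1: there are many regular records.} By Proposition~\ref{super}, w.o.p.\ $\Phi_t$ satisfies \eqref{At}, while the running maximum of $\Phi$ grows by at most $C(\log t)^{10}$ per unit of time. So $[1,t]$ contains at least $ct(\log t)^{-5d-20}$ records.

Let $\delta=1/(10(K_0+1))$. W.o.p., no block with $n\le t$ and $m>t^\delta$ is bad. For $m\le t^\delta$, use Lemma~\ref{bad} and Azuma's inequality within each residue class of $n$ modulo $m$. It follows that w.o.p., for all such $m$, at most $t\varepsilon_m+t^{2/3}$ of the blocks $(n,m)$ with $n\le t$ are bad. The number of irregular $s\le t$ is then at most
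\[
\sum_{a\le m\le t^\delta}(m^{K_0}+1)(t\varepsilon_m+t^{2/3})\le Ct\exp(-ca^{1/5})+2t^{23/30}.
\]
This is $o(t(\log t)^{-K})$ for every $K$. Hence w.o.p.\ there are at least $t^{9/10}$ regular records in $[1,t]$.

In the rest of the proof $s$ is a regular record and $t$ is large. By (B1),
\begin{equation}\label{lip}
|X_s-X_{s-T}|\le C\max(T,a)\qquad\text{for }0\le T\le s .
\end{equation}
In particular $\Phi$ oscillates by at most $Ca$ on $[s-1,s]$. Since $s$ is a record,
\begin{equation}\label{rec}
\theta\cdot(X_s-X_u)\ge\frac\kappa2(A_s-A_u)-Ca\qquad\text{for }0\le u\le s .
\end{equation}

\smallskip
\emph{Step 2: $A_s-A_{s-T}\ge T^{3/4}$ whenever $a^{K_0}\le T\le s$.} Suppose that this fails for some $T$. For $r\in J:=[s-T^{9/10},s]$, write $I(r)=I_1(r)+I_2(r)$, where $I_1$ is the integral over $u\le s-T$.

For such $u$ we have $r-u\ge T/2$. By \eqref{lip} and \eqref{rec}, also $|X_r-X_u|\ge c(A_s-A_u)-CT^{9/10}$. The substitution $y=A_s-A_u$ gives
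\[
I_1(r)\le\int_0^\infty\frac{dy}{T/2+(cy-CT^{9/10})_+^2}\le CT^{-1/10}.
\]
For the remaining part,
\[
\int_JI_2(r)\,dr\le(A_s-A_{s-T})\log(1+T)\le T^{3/4}\log(1+T).
\]
Therefore $I(r)<c_1$ on at least half of $J$.

Take $m_0=\lceil T^{2/K_0}\rceil\ge a$. For $m\ge m_0$ we have $T^{9/10}+2m\le m^{K_0}$. So the regularity of $s$ allows us to apply Lemma~\ref{holes} at every $r\in J$. It gives $W_r\ge cT^{-1/100}$ on half of $J$. Then $A_s-A_{s-T}\ge cT^{89/100}>T^{3/4}$, a contradiction.

\smallskip
\emph{Step 3: the marked agents are behind.} Let $x\in\Mcal^0(s)$ with $|x|>\ell$, and let $s-T$ be the time at which this agent last left contact. At that time its site had norm at most $2\ell$. Since then its displacement is an increment of its martingale. Apply (B2) with $m=\max(\lceil T\rceil+1,a)$ and $n=\max(s-m,0)$. We obtain
\[
|x+X_s-X_{s-T}|\le C\max(T,a)^{3/5}.
\]
If $T<a^{K_0}$, then \eqref{lip} gives $|x|\le Ca^{K_0}\le L$. If $T\ge a^{K_0}$, then $|x|\le CT$, while \eqref{rec} and Step 2 give
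\[
\theta\cdot x\le-cT^{3/4}+CT^{3/5}\le-|x|^{1/2}.
\]
In both cases $x\in B_L$.
\end{proof}

\begin{theorem}\label{tail}
$\PP(\tau(0)>t)$ is negligible.
\end{theorem}

\begin{proof}
Let $L$ be as in Proposition~\ref{behind}, and let $j=\lfloor\sqrt t\rfloor$. Let $s_1$ be the first positive integer with $\Mcal^0(s)\subset B_L$, and let $s_{i+1}$ be the first such integer with $s\ge s_i+j$. These are stopping times for $(\Fcal_s)$. By Proposition~\ref{behind}, w.o.p.\ $s_i\le t$ for all $i\le t^{1/3}$.

Given $\Fcal_{s_i}$, the event $D^j_{s_i}(B_L)$ has probability at least $\exp(-C\sqrt{\log t})\ge t^{-1/10}$, by Lemma~\ref{clean}. It is decided by time $s_{i+1}$. Hence w.o.p.\ it occurs for some $s_i\le t$. By Lemma~\ref{escape} ii) and a union bound, w.o.p.\ $D^j_s(B_L)$ implies $D_s(B_L)$ for every $s\le t$. That $s_i$ is a cut time.
\end{proof}

\section{Splitting the path into weakly dependent pieces}

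We now pass from cut times of a single process to common cut times. In the process started at $u$, let $Z^u(s)$ be the set of sites, at time $s$, of the agents tested up to time $\min(s,\tau(u))$. If $\tau(u)\ge s$, then $\Mcal^u(s)=Z^u(s)$. Otherwise Proposition~\ref{restr} gives $\Mcal^u(s)=Z^u(s)\cup\Mcal^{\tau(u)}(s)$. Iterating, we find
\begin{equation}\label{union}
\Mcal(s):=\bigcup_{u<s}\Mcal^u(s)=\bigcup_{u<s}Z^u(s).
\end{equation}
The set $\Mcal(s)$ is $\Fcal_s$-measurable, and $s$ is a common cut time if $D_s(\Mcal(s))$ holds.

\begin{lemma}\label{old}
$\PP(Z^0(n)\not\subset B_0)$ is negligible in $n$. Consequently, a.s.\ $\Mcal(s)\subset B_L$ for some random $L$.
\end{lemma}

\begin{proof}
Consider an agent that is in contact at some time, but never after $\sqrt n+1$. On $E_{\lceil\sqrt n\rceil}$ its location is $O(\sqrt n)$ when it last leaves contact, and by (B2) it is $O(n^{3/5})$ at time $n$. So its site $x$ at time $n$ satisfies $|x|\le Cn$ and $\theta\cdot x\le-n^{9/10}+Cn^{3/5}$. For large $n$ this gives $x\in B_0$.

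By Theorem~\ref{tail}, w.o.p.\ $\tau(0)\le\sqrt n$, and then all agents counted in $Z^0(n)$ are of this kind. The second claim follows from \eqref{union} and the Borel--Cantelli lemma, as each $Z^u(s)$ is finite.
\end{proof}

Fix $L_0\ge2$ such that $\PP(\Mcal(0)\subset B_{L_0})\ge1/2$.

\begin{proposition}\label{common}
W.o.p., there is a common cut time in $[1,t]$.
\end{proposition}

\begin{proof}
Let $j=\lfloor\sqrt t\rfloor$, and define
\[
V_s:=\{\Mcal^u(s)\subset B_{L_0}\text{ for }s-j\le u<s\}\cap D^j_s(B_{L_0}).
\]
The two events in this intersection are determined by the clocks and coins in $(s-j,s]$ and in $(s,s+j]$, respectively. By Lemma~\ref{clean}, $\PP(V_s)\ge c$. The events $V_j,V_{3j},V_{5j},\ldots$ are independent, so w.o.p.\ $V_s$ occurs for some $s\in[1,t]$.

By Lemma~\ref{old}, w.o.p.\ $Z^u(s)\subset B_0$ for all $s\in[1,t]$ and all $u<s-j$. Then $V_s$ and \eqref{union} imply $\Mcal(s)\subset B_{L_0}$. By Lemma~\ref{escape} ii), w.o.p.\ $V_s$ also implies $D_s(B_{L_0})$ for every $s\in[1,t]$.
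\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{common} and stationarity, a.s.\ there are common cut times arbitrarily far in the past. After a common cut time, all the processes started earlier have the same increments. Hence
\[
Y_k:=\lim_{u\to-\infty}(X^u_k-X^u_{k-1})
\]
exists. Let $\omega_k$ denote the clocks and coins in $(k-1,k]$, shifted to $(0,1]$. These are i.i.d., and $Y_k$ is a fixed function of $(\omega_k,\omega_{k-1},\ldots)$. Thus $(Y_k)$ is stationary, ergodic and adapted to $(\Fcal_k)$.

We have $Y_k=X_k-X_{k-1}$ as soon as $[1,k-1]$ contains a common cut time. Both sides are bounded by $\ell$ times the Poisson number of attempts in $(k-1,k]$. By Proposition~\ref{common} and Cauchy--Schwarz,
\begin{equation}\label{approx}
\big\|Y_k-(X_k-X_{k-1})\big\|_2\quad\text{is negligible in }k .
\end{equation}
Moreover, $X_n-\sum_{k=1}^nY_k$ is a.s.\ eventually constant, and the motion of $X$ within the first $n$ unit intervals is a.s.\ $O(\log n)$. The ergodic theorem gives \eqref{lln}, with $v=\E[Y_1]$.

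For \eqref{clt} we use Gordin's decomposition \cite{G}. Since $X$ is independent of $\Fcal_0$, \eqref{approx} shows that $\|\E[Y_k-v\mid\Fcal_0]\|_2$ is summable. So we can define, in $L^2$,
\[
G_k:=\sum_{i>k}\E[Y_i-v\mid\Fcal_k],\qquad\Delta_k:=Y_k-v+G_k-G_{k-1}.
\]
The $\Delta_k$ are stationary, ergodic martingale differences, and
\begin{equation}\label{gordin}
\sum_{k=1}^n(Y_k-v)=\sum_{k=1}^n\Delta_k+G_0-G_n .
\end{equation}
As $(G_k)$ is stationary and square integrable, $\max_{k\le n}|G_k|/\sqrt n\to0$ in probability. Theorem~\ref{mclt} yields \eqref{clt}, with $\Sigma=\E[\Delta_1\Delta_1^{\mathsf T}]$.

Next we show that $\theta\cdot v>0$. By Proposition~\ref{super}, a.s.\ $\theta\cdot X_n\ge n^{9/10}$ for large $n$. This excludes $\theta\cdot v<0$ by \eqref{lln}, and $\theta\cdot v=0$ by \eqref{clt}.

It remains to prove that $\Sigma$ is non-degenerate. Suppose that $w\cdot\Sigma w=0$, and let $q(z)>0$. We must show that $w\cdot z=0$. Replace $\omega_1$ by an independent copy $\omega_1'$, and mark the resulting variables with a prime. Any square integrable function of $(\omega_k)$ can be approximated by a function of finitely many coordinates, so $G_n-G_n'\to0$ in $L^2$. Also $G_0=G_0'$ and $w\cdot\Delta_k=w\cdot\Delta'_k=0$. Hence \eqref{gordin} gives
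\begin{equation}\label{zero}
w\cdot\sum_{k=1}^n(Y_k'-Y_k)\longrightarrow0\qquad\text{in probability.}
\end{equation}
On the other hand, the following three independent events have positive probability:
\begin{itemize}
\item $\Mcal(0)\subset B_{L_0}$;
\item $\omega_1$ contains no attempt;
\item in $\omega_1'$, the bonds bring an agent from outside $B_{L_0}$ to the site $z$, and the only attempt tests this agent, with coin $0$.
\end{itemize}
On their intersection $Y_1=0$ and $Y_1'=z$. By Lemma~\ref{old}, for some fixed $L$ the intersection still has positive probability if we also require $\Mcal(1)\cup\Mcal'(1)\subset B_L$. The event $D_1(B_L)$ is independent of all this, and has positive probability by Lemma~\ref{clean}. It makes $1$ a common cut time in both systems, so that $Y_k=Y_k'$ for all $k\ge2$. Thus, with positive probability, the expression in \eqref{zero} equals $w\cdot z$ for every $n$. We conclude that $w\cdot z=0$.
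\end{proof}

\section{Appendix}

We state the two martingale results used above. The first is Freedman's inequality \cite{F}; for continuous time see \cite[Appendix B]{SW}.

\begin{theorem}\label{freedman}
Let $U$ be a right-continuous martingale with jumps bounded by $J$ and with predictable variation at most $V$ on $[0,t]$. Then
\[
\PP\Big(\sup_{s\le t}|U_s-U_0|\ge x\Big)\le2\exp\Big(-\frac{x^2}{2(V+Jx)}\Big).
\]
\end{theorem}

The second follows from the martingale invariance principle \cite[Chapter VIII]{JS} and the ergodic theorem.

\begin{theorem}\label{mclt}
Let $(\Delta_k)$ be stationary, ergodic, square integrable martingale differences in $\R^d$. Then $n^{-1/2}\sum_{1\le k\le nt}\Delta_k$, $t\ge0$, converges weakly to Brownian motion with covariance $\E[\Delta_1\Delta_1^{\mathsf T}]$.
\end{theorem}

Finally we check \eqref{heat}. The Fourier transform of $g_r$ is $e^{-r\psi(k)}$, where $\psi(k)=\sum_zp(z)(1-\cos k\cdot z)$. On $[-\pi,\pi]^d$ we have $c|k|^2\le\psi(k)\le C|k|^2$ and $|\nabla\psi(k)|\le C|k|$. Fourier inversion and Plancherel's identity bound the four quantities in \eqref{heat}, read row by row, by constant multiples of $r^{-d/2}$, $r^{-(d+1)/2}$, $r^{-(d+2)/2}$ and $r^{-(d+2)/2}$. Two integrations by parts give, for $r\ge1$,
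\[
|x|^2\,|g_r(x+z)-g_r(x)|\le C\int\big(1+r|k|+r^2|k|^3\big)e^{-cr|k|^2}\,dk\le C .
\]
Together these prove \eqref{heat}.

\end{document}
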